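\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Total dissipation of all initial data at the Osgood threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\omega$ be a concave, non-Osgood modulus of continuity, $d\ge2$ and $q>0$. We construct a single divergence-free field $u\in L^\infty([0,1];C^\omega(\T^d))$ for which every mean-free solution of the advection--diffusion equation satisfies $\|f^\nu(1)\|_{L^\infty}\le C\nu^q\|f_0\|_{L^1}$. At this regularity, Liss, Luan and Tan had obtained partial dissipation with a field adapted to the datum. For our field, any two bounded functions with the same mean are joined by a bounded solution of the transport equation. We also determine, up to dimensional constants, the shortest dissipation time allowed by any concave modulus. Finally, for $d\ge3$ and every non-Osgood modulus, we construct an autonomous field whose decay rate is uniform in the diffusivity and in the data.
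\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be a bounded divergence-free velocity field on $\T^d=\R^d/\Z^d$, $d\ge2$. A passive scalar with diffusivity $\nu>0$ solves
\begin{equation}\label{eq:ADE}
\partial_tf^\nu+u\cdot\nabla f^\nu=\nu\Delta f^\nu,\qquad f^\nu(0)=f_0.
\end{equation}
We write $\Phi^\nu_{s,t}$ for the solution operator from time $s$ to time $t$, and $\|\cdot\|_0$ for the operator norm on the mean-free functions in $L^2$. The energy identity
\[
\|f^\nu(t)\|_{L^2}^2+2\nu\int_0^t\|\nabla f^\nu(s)\|_{L^2}^2\dd s=\|f_0\|_{L^2}^2
\]
shows that $\Phi^\nu_{s,t}$ is a contraction. A mean-free datum is \emph{anomalously dissipated} if the second term stays bounded away from zero as $\nu\to0$. The dissipation is \emph{total} if the first term tends to zero.

Whether this can happen depends on the regularity of $u$. In this paper a \emph{modulus} is a continuous, nondecreasing, concave function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$, normalized by $\omega(1)=1$. We set
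\[
\|g\|_{C^\omega}=\|g\|_{L^\infty}+\sup_{x\ne y}\frac{|g(x)-g(y)|}{\omega(|x-y|)},
\qquad I_\omega(\nu)=\int_\nu^1\frac{\mathrm dr}{\omega(r)}.
\]
The modulus is \emph{non-Osgood} if $I_\omega(0)<\infty$. When $I_\omega(0)=\infty$, fields in $L^\infty_tC^\omega_x$ have unique trajectories and cannot dissipate anomalously.

For H\"older fields the theory is well developed. The first deterministic example is due to Drivas, Elgindi, Iyer and Jeong \cite{DEIJ}, and it was followed by the constructions of Colombo, Crippa and Sorella \cite{CCS} and of Armstrong and Vicol \cite{AV}. The strongest conclusion is that of Hess-Childs and Rowan \cite{HR,HR2}. For each $\alpha<1$ they obtain total dissipation of all data by one field in $L^\infty_tC^\alpha_x$, at the rate $\nu^{(1-\alpha)^2/12}$ in $L^1$. They remark in \cite{HR} that a refinement would reach all $\alpha<1$ at once, at the price of a sub-algebraic rate.

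Less is known near the Osgood threshold. Elgindi and Liss \cite{EL} proved partial dissipation of all smooth data for $\omega(r)\approx r|\log r|^p$, $p>3$. Liss, Luan and Tan \cite{LLT} recently reached every non-Osgood modulus. Their theorem concerns the datum $\cos(mx)$ for one large $m$ and guarantees the loss of a fixed fraction of its energy. It extends to other data, but the field then changes with the datum. These results leave the following question.

\begin{center}
\emph{Does every non-Osgood modulus allow one field to dissipate all the energy of all data?}
\end{center}

\noindent We show that it does, with an algebraic rate of any prescribed order.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $q>0$. There is $C=C(d,q)$ with the following property. For every non-Osgood modulus $\omega$ there is a continuous divergence-free field $u$ on $[0,1]\times\T^d$, with $\sup_t\|u(t)\|_{C^\omega}\le CI_\omega(0)$, such that
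\begin{equation}\label{eq:main}
\|f^\nu(1)\|_{L^\infty}\le C\nu^q\|f_0\|_{L^1}
\end{equation}
for all $\nu\in(0,1]$ and all mean-free $f_0\in L^1(\T^d)$. In particular, every mean-free $f_0\in L^2$ satisfies
\[
\lim_{\nu\to0}\nu\int_0^1\|\nabla f^\nu(t)\|_{L^2}^2\dd t=\frac12\|f_0\|_{L^2}^2.
\]
\end{theorem}

\begin{remark}
The field is locally Lipschitz away from finitely many times. It can be taken in $C([0,1];C^\omega)$: apply the theorem to a non-Osgood modulus that is $o(\omega)$ at zero, which exists by \cite[Section 2.3]{CK}. The field depends on $q$. We do not know whether one field can satisfy \eqref{eq:main} for every $q$.
\end{remark}

For every non-Osgood modulus, non-uniqueness for the transport equation was proved in \cite{CK} for integrable solutions and in \cite{LLT} for bounded ones. For our field, the mean is the only relation between the initial and final states.

\begin{theorem}\label{thm:transport}
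Let $u$ be as in Theorem~\ref{thm:main}. For any $f_0,f_1\in L^\infty(\T^d)$ with the same mean, the equation $\partial_tf+u\cdot\nabla f=0$ has a bounded, weakly continuous distributional solution with $f(0)=f_0$ and $f(1)=f_1$.
\end{theorem}

Since the constant in Theorem~\ref{thm:main} does not depend on $\omega$, we also obtain a sharp statement on both sides of the threshold.

\begin{theorem}\label{thm:time}
For $d\ge2$ there are $C_d,\nu_d>0$ such that the following holds for every modulus $\omega$, Osgood or not. Call a divergence-free field on $[0,\infty)\times\T^d$ admissible if $\sup_t\|u(t)\|_{C^\omega}\le1$.
\begin{enumerate}
\item There is an admissible field, independent of $\nu$, with $\|\Phi^\nu_{0,t}\|_0\le\nu$ whenever $\nu\le\nu_d$ and $t\ge C_dI_\omega(\nu)$.
\item Every admissible field has $\|\Phi^\nu_{0,t}\|_0\ge\frac12$ whenever $\nu\le\nu_d$ and $t\le I_\omega(\nu)/40$.
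\end{enumerate}
\end{theorem}

For Lipschitz fields this is the known time scale $\log(1/\nu)$ \cite{BBP,ELM}, and for log-Lipschitz fields it is $\log\log(1/\nu)$. Part (2) is a routine pair dispersion estimate; compare \cite{DE,HR2}. It shows that the bound on $u$ in Theorem~\ref{thm:main} is optimal up to the constant.

Autonomous H\"older fields can also dissipate anomalously, even in the plane, as shown by Johansson and Sorella \cite{JS}. Our last result treats all data at once and reaches the Osgood threshold.

\begin{theorem}\label{thm:auto}
Let $d\ge3$ and let $\omega$ be non-Osgood. There are an autonomous divergence-free field $U\in C^\omega(\T^d)$ and $c>0$ such that
\[
\|\Phi^\nu_{0,t}\|_0\le5e^{-ct}\qquad\text{for all }t\ge0\text{ and }\nu\in(0,1].
\]
No continuous autonomous divergence-free field on $\T^2$ has this property.
\end{theorem}

\subsection{Main ideas and comparison with \cite{LLT} and \cite{HR}}

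A cascade toward a single final time, as in \cite{EL,LLT}, cannot prove Theorem~\ref{thm:main}. If $u$ is bounded and locally Lipschitz on $[0,1)$, its flow extends to a measure-preserving map $X_1$ at time $1$, and data of the form $g\circ X_1$ lose no energy as $\nu\to0$. The scheme of \cite{HR} avoids this by merging grid cells from small scales to large, with a full cascade for each merger. Even with bounded strain at each step, this nesting takes a time comparable to $\int_0^1\log(1/r)\dd r/\omega(r)$, which can be infinite for a non-Osgood modulus.

We treat high and low frequencies by different flows. For high frequencies we use alternating shears with the frequencies and durations of \cite{LLT}. We also borrow two devices from that paper: averaging over translations removes cross terms, and continuity in $\nu$ selects one realization for all diffusivities. Our shears are sinusoidal, as in the model of Pierrehumbert \cite{P}; see \cite{BC} for a Fourier analysis of that model at large amplitude and $\nu=0$. Randomizing the amplitude as well as the phase, we show that a mode $\xi$ keeps on average at most $C|\xi|^{-3/2}$ of its energy. This bound is square summable on $\Z^2$, which gives control of a Hilbert--Schmidt norm.

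The main new ingredient handles the low frequencies. Large-scale motion can be repeated only a bounded number of times, so approximate mixing is not enough. We construct a flow under which the initial and final positions of a particle are \emph{exactly} independent. It acts only at the scales $r_j=2^{-L^j}$. By Cauchy condensation, the non-Osgood condition leaves time for $O(\log(1/r_j))$ turnovers at scale $r_j$. That many iterates of a hyperbolic map make the mixing error polynomially small, and Brouwer's theorem then provides a perturbation that removes it.

Section~\ref{sec:field} states the properties of the two flows, which are built in Sections~\ref{sec:shear} and~\ref{sec:mix}. The theorems are proved in Sections~\ref{sec:main}--\ref{sec:auto}.

\section{The velocity field and the Osgood condition}\label{sec:field}

By concavity, $r/\omega(r)$ is nondecreasing and at most $1$ on $(0,1]$. Hence every modulus satisfies
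\begin{equation}\label{eq:I}
1-\nu\le I_\omega(\nu)\le\log(1/\nu),\qquad I_\omega(\nu^p)\le pI_\omega(\nu)\quad(p\ge1).
\end{equation}
Replacing $\omega(r)$ by $\min\{\omega(r),\sqrt r\}$ increases $I_\omega$ by at most $2$. In all constructions we may therefore assume $\omega(r)\le\sqrt r$.

Until the end of Section~\ref{sec:main} we fix such a modulus with $I=I_\omega(0)<\infty$. There the constants $C,c$ do not depend on $\omega$ or $\nu$. We write $e_\xi(x)=e^{2\pi i\xi\cdot x}$.

\subsection{Steps and their durations}
For $0<r\le1$ let $\tau(r)=r/(I\omega(r))$. This function is nondecreasing, and
\begin{equation}\label{eq:tau}
\tau(r/2)\ge\tfrac12\tau(r),\qquad \frac{\sqrt r}I\le\tau(r)\le1,\qquad\int_0^1\tau(r)\frac{\mathrm dr}r=1.
\end{equation}
Let $L\ge2$ be an integer, $r_j=2^{-L^j}$ for $j\ge0$, and $r_{-1}=1$. Then $\log(r_{j-1}/r_j)\ge\frac12L^j\log2$. Comparison with the integral in \eqref{eq:tau} gives
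\begin{equation}\label{eq:budget}
\sum_{n\ge0}\tau(2^{-n})\le C,\qquad\sum_{j\ge0}L^j\tau(r_j)\le C.
\end{equation}

A \emph{step of scale $r$} is a field $u(t,x)=\tau(r)^{-1}v((t-t_0)/\tau(r),x)$ on an interval $[t_0,t_0+\tau(r)]$. Here $v(s,x)$ is Lipschitz and divergence free on $[0,1]\times\T^2$, vanishes at $s=0,1$, and satisfies
\[
|v|+|\partial_sv|\le C_0r,\qquad|\nabla v|\le C_0.
\]
The absolute constant $C_0$ is large enough to cover the steps built below. The flow map of a step preserves area, moves points by at most $C_0r$, and is bi-Lipschitz with constant $e^{C_0}$. Its inverse is the flow map of the reversed step $-v(1-s,x)$.

Suppose that $u$ consists of steps on non-overlapping time intervals and vanishes at all other times. Since $\min\{r,h\}\,\omega(r)/r\le\omega(h)$ and $r/\tau(r)^2\le I^2$, we have
\begin{equation}\label{eq:reg}
\|u(t)\|_{C^\omega}\le CI,\qquad\|u(t)-u(t')\|_{L^\infty}\le CI^2|t-t'|.
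\end{equation}
We call $u$ a \emph{block} on $[0,T]$ if, in addition, $T$ is an absolute constant and $u$ vanishes outside $[1,T-1]$.

\subsection{The two blocks}
In Theorem~\ref{thm:auto} time is replaced by a space variable, which itself diffuses. We therefore allow a small error in time. A \emph{$\nu$-clock} is a continuous function $\theta$ with
\[
|\theta(t)-t|\le\delta_\nu:=\frac{\nu^{1/3}}{100I^2}.
\]
Given $\nu\in(0,1]$ and a deterministic $\nu$-clock, the \emph{operator of a block} is $\Phi^\nu_{0,T}$ for the field $u(\theta(t),x)$. Theorems~\ref{thm:main}--\ref{thm:time} use only $\theta(t)=t$.

\begin{lemma}[Cascade]\label{lem:cascade}
There is a random block, whose law is invariant under spatial translations, such that for every $\nu\in(0,1]$ and every $\nu$-clock its operator $D$ satisfies
\[
\E\|De_\xi\|_{L^2}^2\le C|\xi|^{-3/2},\qquad\xi\in\Z^2\setminus\{0\}.
\]
\end{lemma}

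\begin{lemma}[Exact mixing]\label{lem:mixer}
There are an absolute constant $\beta_0>0$ and a deterministic block such that for every $\nu\in(0,1]$ and every $\nu$-clock its operator $\mathcal S$ satisfies
\[
|\langle\mathcal Se_\xi,e_\zeta\rangle|\le C(|\xi|+|\zeta|)\nu^{\beta_0},\qquad\xi,\zeta\in\Z^2\setminus\{0\}.
\]
\end{lemma}

Translation invariance is used as follows. If the law of a random contraction $\Psi$ is invariant under conjugation by translations, then $\E\Psi^*\Psi$ is a Fourier multiplier. Thus, for deterministic $g$,
\begin{equation}\label{eq:avg}
\E\|\Psi g\|_{L^2}^2=\sum_\xi|\widehat g(\xi)|^2\,\E\|\Psi e_\xi\|_{L^2}^2.
\end{equation}

\section{Fourier mass transfer for random shears}\label{sec:shear}

In this section we prove Lemma~\ref{lem:cascade}. Points of $\T^2$ are written $(x,y)$ and frequencies $(k,\ell)$.

\subsection{A single shear}
Let $A\ge1$, let $a$ be uniformly distributed in the complex disc $|a|\le A$, and let $N\ge1$ be an integer. On an interval $[0,\tau]$ consider
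\begin{equation}\label{eq:shear}
u(t,x,y)=\frac{\gamma(t)}{2\pi N}\bigl(\re(ae^{2\pi iNy}),0\bigr),\qquad\gamma\ge0,\quad\frac12\le\int_0^\tau\gamma\le2.
\end{equation}
This flow sends $e_{k,\ell}$ to a combination of the modes $e_{k,\ell+pN}$, $p\in\Z$. Set
\[
K(p)=\E|\langle\Phi^\nu_{0,\tau}e_{k,\ell},e_{k,\ell+pN}\rangle|^2,\qquad\kappa=|k|/N.
\]
Then $\sum_pK(p)\le1$.

\begin{lemma}\label{lem:shear}
There is an absolute constant $C$, independent of $A$, such that
\[
K(p)\le\frac C{A\kappa}\quad\text{if }\kappa\ge A,\qquad\qquad K(p)\le e^{-|p|}\quad\text{if }|p|\ge8A\kappa.
\]
\end{lemma}

\begin{proof}
For $b\in\mathbb C$ let $c_p(b)=\frac1{2\pi}\int_0^{2\pi}\exp(-i\re(be^{is})-ips)\dd s$. We claim that
\begin{equation}\label{eq:bessel}
\int_{|b|\le R}|c_p(b)|^2\dd b\le CR,\qquad|c_p(b)|\le e^{2|b|-|p|}.
\end{equation}
The first bound is a case of the Agmon--H\"ormander estimate \cite{AH}. To prove it, split the circle into four arcs, on each of which $|\sin s|$ or $|\cos s|$ is at least $1/\sqrt2$. On an arc of the first kind, use $\cos s$ as the variable, apply Plancherel's theorem in $\re b$, and integrate over $|\operatorname{Im}b|\le R$. On the other arcs, exchange the roles of $\re b$ and $\operatorname{Im}b$. For the second bound, write $\re(be^{is})=|b|\cos(s+\arg b)$, shift the contour by $\pm i$, and use $\sinh1<2$.

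Let $B$ be a standard Brownian motion and put
\[
J=\int_0^\tau\gamma(t)\exp\bigl(2\pi iN\sqrt{2\nu}B_{\tau-t}\bigr)\dd t.
\]
The Feynman--Kac formula in the variable $y$ gives
\[
\Phi^\nu_{0,\tau}e_{k,\ell}=e^{-4\pi^2\nu k^2\tau}e_{k,\ell}\,
\E_B\Bigl[e^{2\pi i\ell\sqrt{2\nu}B_\tau}\exp\Bigl(-i\frac kN\re(aJe^{2\pi iNy})\Bigr)\Bigr].
\]
By Jensen's inequality,
\[
K(p)\le e^{-8\pi^2\nu k^2\tau}\,\E_B\E_a|c_p(kaJ/N)|^2.
\]
Since $|kaJ/N|\le2A\kappa$, the second assertion follows from \eqref{eq:bessel}.

For the first, \eqref{eq:bessel} bounds the inner expectation by $C/(A\kappa)$ when $|J|\ge1/4$. Also $\E_B|J-\int\gamma|^2\le C\nu N^2\tau$, so the event $|J|<1/4$ has probability at most $C\nu N^2\tau$. Its contribution is at most $C\nu N^2\tau e^{-8\pi^2\nu k^2\tau}\le C\kappa^{-2}\le C/(A\kappa)$.
\end{proof}

\subsection{A Lyapunov function}
Let $N_n=2^n$ and define
\[
m_n(k,\ell)=\frac1{N_n}\begin{cases}|k|+|\ell|/A,&n\text{ even},\\|\ell|+|k|/A,&n\text{ odd},\end{cases}
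\qquad V_n=\min\bigl\{1,(17A/m_n)^{3/2}\bigr\}.
\]

\begin{lemma}\label{lem:lyap}
If $A$ is a sufficiently large absolute constant, $n$ is even and $N=N_n$, then
\[
\sum_pK(p)V_{n+1}(k,\ell+pN)\le V_n(k,\ell).
\]
\end{lemma}

\begin{proof}
Put $\mu=\ell/N$ and $m=m_n(k,\ell)=\kappa+|\mu|/A$. We may assume $m>17A$, since otherwise the right-hand side is $1$. Write
\[
m'=m_{n+1}(k,\ell+pN)=\tfrac12\bigl(\kappa/A+|\mu+p|\bigr).
\]

Suppose that $|\mu|\le16A\kappa$. Then $\kappa\ge m/17>A$, and Lemma~\ref{lem:shear} gives
\[
\sum_pK(p)(m')^{-3/2}\le\frac C{A\kappa}\Bigl(\frac\kappa A\Bigr)^{-1/2}\le CA^{-1/2}m^{-3/2}.
\]

Suppose instead that $|\mu|>16A\kappa$. Then $|\mu|\ge Am/2$. For $|p|\le|\mu|/2$ we have $m'\ge Am/8$, so these terms contribute at most $(8/A)^{3/2}V_n$. The remaining terms have $|p|\ge8A\kappa$ and contribute at most
\[
\sum_{|p|>|\mu|/2}e^{-|p|}\le C|\mu|^{-3/2}\le CA^{-3/2}V_n.
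\]
In both cases the sum is at most $CA^{-1/2}V_n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cascade}]
Fix $A$ as in Lemma~\ref{lem:lyap}. Let $\eta$ be the tent function with support $[\frac12,\frac34]$ and height $8$, so that $\int\eta=1$. Put $\tau_n=\tau(1/N_n)$, $t_0=1$ and $t_{n+1}=t_n+\tau_n$. On $[t_n,t_{n+1}]$ use the shear \eqref{eq:shear} with $N=N_n$, with $\gamma(t)=\tau_n^{-1}\eta((t-t_n)/\tau_n)$, and with an independent amplitude $a_n$. Exchange the coordinates when $n$ is odd. By \eqref{eq:budget} this defines a block. Its law is translation invariant because the law of $a_n$ is rotation invariant.

Fix $\nu$ and a $\nu$-clock. Let $n_*$ be the first index with $\nu\tau_nN_n^2\ge1$, which exists by \eqref{eq:tau}. For $n<n_*$, \eqref{eq:tau} gives $1>\nu\tau_nN_n^2\ge\nu I^{-4}\tau_n^{-3}$. Since $\tau_{n+1}\ge\tau_n/2$ and $\tau_0=1/I$, it follows that $\delta_\nu\le\tau_n/50$ for all $n\le n_*$.

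For these $n$, the field $u(\theta(t),\cdot)$ on $[t_n,t_{n+1}]$ is therefore a nonnegative multiple of the $n$th shear. It vanishes on the first quarter of the interval. The integral of its time profile differs from $1$ by at most $16/50$, so Lemmas~\ref{lem:shear} and~\ref{lem:lyap} apply.

Let $d_n(\xi)=\E\|\Phi^\nu_{t_n,T}e_\xi\|_{L^2}^2$. For $n=n_*$, pure diffusion on the first quarter of the interval gives
\[
d_n(\xi)\le\exp(-2\pi^2\nu\tau_n|\xi|^2)\le\exp(-m_n(\xi)^2)\le V_n(\xi).
\]
For even $n<n_*$, independence and \eqref{eq:avg} give $d_n(k,\ell)=\sum_pK(p)d_{n+1}(k,\ell+pN_n)$. The same holds for odd $n$ with the coordinates exchanged. Backward induction with Lemma~\ref{lem:lyap} yields $d_0\le V_0\le C|\xi|^{-3/2}$. Diffusion on $[0,1]$ only damps $e_\xi$, so $\E\|De_\xi\|_{L^2}^2\le d_0(\xi)$.
\end{proof}

\section{Proof of the exact mixing lemma}\label{sec:mix}

We first realize a linear hyperbolic map by a Lipschitz flow in a square. We then perturb its iterates to make two given partitions independent, and apply this at all the scales $r_j$.

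\subsection{A hyperbolic map of the square}
Let
\[
M=\begin{pmatrix}13&8\\8&5\end{pmatrix},\qquad\lambda=9+4\sqrt5,
\]
and let $\ee_\pm$ be orthonormal eigenvectors with $M\ee_\pm=\lambda^{\pm1}\ee_\pm$. We write $\partial_\pm$ for the derivatives along them. For $\xi\in\Z^2\setminus\{0\}$ we have $\sqrt5\,|\xi\cdot\ee_+||\xi\cdot\ee_-|=|\xi_1^2-\xi_1\xi_2-\xi_2^2|\ge1$, so
\begin{equation}\label{eq:dioph}
|\xi\cdot\ee_\pm|\ge c/|\xi|.
\end{equation}
Since $M$ is the identity modulo $4$, it fixes the four points of $\T^2$ with $2x=0$ and the points $\pm p$, where $p=(\frac14,\frac14)$. We call these the six \emph{special points}. Let $Q=(0,1)^2$.

The next lemma follows Katok's passage from the torus to the sphere and then to the disc \cite{Katok}. Lipschitz regularity suffices here, so we do not need his slowing down near the fixed points. We use two classical facts.
\begin{itemize}
\item[(a)] On a compact connected oriented surface with boundary, two smooth positive area forms of equal total area differ by a diffeomorphism that fixes the boundary pointwise \cite{Moser,Banyaga}.
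\item[(b)] Every compactly supported area-preserving diffeomorphism of $Q$ is the time-one map of a smooth, compactly supported, time-dependent divergence-free field. This is the standard combination of Smale's theorem \cite{Smale} with Moser's method \cite{Moser}.
\end{itemize}

\begin{lemma}\label{lem:model}
There are a field $v_*$ and a map $\sigma:\T^2\setminus\{\pm p\}\to Q$ with the following properties.
\begin{enumerate}
\item The field $v_*(s,x)$ is Lipschitz on $[0,1]\times\overline Q$, divergence free, tangent to $\partial Q$, and zero at $s=0,1$.
\item The map $\sigma$ is measure preserving and locally Lipschitz, with $|\nabla\sigma(x)|\le C/\dist(x,\pm p)$. Its fibers are the sets $\{x,-x\}$. Away from the special points it is a smooth local diffeomorphism with constant Jacobian.
\item The time-one map $\F$ of $v_*$ satisfies $\F\circ\sigma=\sigma\circ M$.
\end{enumerate}
\end{lemma}

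\begin{proof}
The quotient of $\T^2$ by $x\mapsto-x$ is a sphere with four cone points. In polar coordinates $(\rho,\vartheta)$ about each of them, take $\rho e^{2i\vartheta}$ as a chart. Near $p$ use the coordinates $(\rho^2,\vartheta)$, with $\vartheta$ measured from $\ee_+$, and replace $p$ by the circle $\{\rho^2=0\}$. We obtain a smooth closed disc $\widehat P$. In all these charts, the image of Lebesgue measure has constant positive density.

In the same way, the charts $\rho e^{2i\vartheta}$ at the four corners make $\overline Q$ a smooth closed disc $\widehat Q$ with a smooth area form. These charts are bi-Lipschitz. By (a), there is an area-preserving diffeomorphism $\widehat P\to\widehat Q$ that takes the four boundary points $\vartheta\in\frac\pi2\Z$ to the corners. Let $\sigma$ be its composition with the quotient map. Property (2) follows from the form of the charts. The relation in (3) defines an area-preserving homeomorphism $\F$ of $Q$.

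Choose an even smooth function $H$ on $\T^2$ that equals $(\log\lambda)x_+x_-$ near each special point, where $x_\pm$ are eigencoordinates centered there. Near these points, the time-one map of $\partial_-H\,\ee_+-\partial_+H\,\ee_-$ agrees with $M$. Write $H=\widetilde H\circ\sigma$.

We claim that $\widetilde H\in C^{1,1}(\overline Q)$. In the chart at a cone point, $H$ is homogeneous of degree two and smooth away from the origin. Near $\partial\widehat P$ it is the smooth function $\frac12(\log\lambda)\rho^2\sin2\vartheta$. This vanishes on the boundary, and its differential vanishes at the four marked points. A corner chart has bounded first derivatives, and its second derivatives are $O(1/s)$ at distance $s$ from the corner. The chain rule thus bounds the second derivatives of $\widetilde H$, which proves the claim.

Hence $\sigma$ carries the Hamiltonian field of $H$ to a constant multiple of $\nabla^\perp\widetilde H$, which is Lipschitz and tangent to $\partial Q$. Its time-one map $\F_0$ agrees with $\F$ near $\partial Q$ and near the images of the cone points. So $\F\circ\F_0^{-1}$ is a smooth, compactly supported, area-preserving diffeomorphism, and (b) applies. Run the two flows in succession, with smooth cutoffs in time.
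\end{proof}

We will need the following equidistribution estimate. For a Lipschitz function $\Theta$ on $\T^6$,
\begin{equation}\label{eq:equi}
\Bigl|\int_{\T^2}\Theta(x,M^{-k}x,M^kx)\dd x-\int_{\T^6}\Theta\Bigr|\le C\lambda^{-k/2}\|\nabla\Theta\|_{L^\infty}.
\end{equation}
Indeed, let $R=c\lambda^{k/2}$ with $c$ small. Suppose that $\xi_1+M^{-k}\xi_2+M^k\xi_3=0$ with $\xi_i\in\Z^2$ and $|\xi_i|\le R$. Taking components along $\ee_\pm$ and using \eqref{eq:dioph}, we find $\xi_3=\xi_2=0$, and hence $\xi_1=0$. So the two integrals agree for trigonometric polynomials with frequencies at most $R$. Convolution with a band-limited Schwartz kernel approximates $\Theta$ by such a polynomial to within $C\|\nabla\Theta\|_{L^\infty}/R$.

\subsection{Exact independence in one cell}
Consider a partition of $Q$ into at most $\Lambda$ Borel sets of equal area, where $\Lambda\ge2$. We say that it has \emph{complexity at most $\Lambda$} if, for every $\delta>0$, the points $x\in Q$ for which $B(x,\delta)$ meets more than one of these sets have total area at most $\Lambda\delta$.

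\begin{lemma}\label{lem:exact}
There is an absolute constant $C$ with the following property. Let $\{E_i\}$ and $\{F_j\}$ be partitions of complexity at most $\Lambda$, and let $k\ge C\log\Lambda$ be an integer. Then there is a smooth, compactly supported, autonomous divergence-free field on $Q$, of $C^1$ norm at most $C$, whose time-one map $\psi$ satisfies
\[
|\F^k\psi\F^k(E_i)\cap F_j|=|E_i||F_j|\qquad\text{for all }i,j.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: lifting to the torus.} Let $E_i'=\sigma^{-1}E_i$ and $F_j'=\sigma^{-1}F_j$. These sets are symmetric under $x\mapsto-x$. If $\delta\le1$ and $\dist(z,\pm p)\ge2\sqrt\delta$, then $\sigma B(z,\delta)\subset B(\sigma z,C\sqrt\delta)$. Therefore
\begin{equation}\label{eq:bdry}
\bigl|\{z:B(z,\delta)\text{ lies in no single }E_i'\}\bigr|\le C\Lambda\sqrt\delta,
\end{equation}
and the same holds for the $F_j'$. Each of these sets has area at least $1/\Lambda$, so it contains a ball of radius $c\Lambda^{-4}$.

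Choose even smooth probability densities $b_i$ and $b_j'$, supported in $E_i'$ and $F_j'$ respectively, with $C^{10}$ norms at most $\Lambda^C$. By \eqref{eq:dioph} and Fourier series, the equations
\[
\partial_-\alpha_i=b_i-1,\qquad\partial_+\alpha_j'=b_j'-1
\]
have odd, real, smooth solutions with $C^3$ norms at most $\Lambda^C$.

\emph{Step 2: a family of perturbations.} Let $\mathcal V$ be the space of real matrices $a=(a_{ij})$ whose row and column sums vanish, with the maximum norm. For $a\in\mathcal V$ put
\[
K_a(z,w)=\sum_{i,j}a_{ij}\alpha_i(z)\alpha_j'(w),\qquad\eps=\|K_a\|_{C^3(\T^4)}\le\Lambda^{C_1}|a|.
\]
We only consider $a$ for which $\eps$ is below a small absolute constant. Since the row and column sums vanish, $\partial^z_-\partial^w_+K_a=\sum a_{ij}b_i(z)b'_j(w)$. Thus
\begin{equation}\label{eq:dual}
\int_{E_i'\times F_j'}\partial_-^z\partial_+^wK_a=a_{ij}.
\end{equation}

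Fix an even smooth function $\chi:\T^2\to[0,1]$ that vanishes near the special points and has mean $\bar\chi>0$. Define
\[
H_a(x)=\lambda^{-2k}\chi(x)K_a(M^{-k}x,M^kx),\qquad Y_a=\partial_+H_a\,\ee_--\partial_-H_a\,\ee_+.
\]
The field $Y_a$ is odd and divergence free, with $\|Y_a\|_{C^1}\le C$ and $|Y_a|\le C\lambda^{-k}$. It therefore descends through $\sigma$ to a field on $Q$ of the required kind. Let $\psi_a$ be the time-one map of $Y_a$, and set
\[
G_{ij}(a)=\int_{\T^2}\one_{E_i'}(M^{-k}x)\one_{F_j'}(M^k\psi_ax)\dd x-|E_i||F_j|.
\]
Since $\psi_a$ preserves area and depends continuously on $a$, the map $G$ is continuous with values in $\mathcal V$. It remains to find a zero of $G$.

\emph{Step 3: a flow on $\T^4$.} Along a trajectory $x(t)$ of $Y_a$, $0\le t\le1$, put $z=M^{-k}x$ and $w=M^kx$. The chain rule and the bound on $|Y_a|$ give
\[
(\dot z,\dot w)=\chi(x(0))\,\Xi(z,w)+O(\lambda^{-k}),\qquad
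\Xi=\bigl(\partial_+^wK_a\,\ee_-,\ -\partial_-^zK_a\,\ee_+\bigr).
\]
Let $W(x,z,w)$ be the second component of the flow of $\Xi$ at time $\chi(x)$, started from $(z,w)$. This map is $C$-Lipschitz and does not depend on $k$. By Gronwall's inequality,
\begin{equation}\label{eq:W}
M^k\psi_ax=W(x,M^{-k}x,M^kx)+O(\lambda^{-k}).
\end{equation}

Since $\|\Xi\|_{C^2}\le C\eps$, we have $W=w+O(\eps)$ and
\[
\det\nabla_wW=1-\chi(x)\partial_-^z\partial_+^wK_a(z,w)+O(\eps^2).
\]
For fixed $x$ and $z$, the map $w\mapsto W$ is thus a diffeomorphism of $\T^2$. It pushes Lebesgue measure forward to the density $1+\chi(x)\partial_-^z\partial_+^wK_a(z,\cdot)+O(\eps^2)$, which is at most $2$. With \eqref{eq:dual}, we obtain
\begin{equation}\label{eq:limit}
\int_{\T^6}\one_{E_i'}(z)\one_{F_j'}(W(x,z,w))=|E_i||F_j|+\bar\chi a_{ij}+O(\eps^2).
\end{equation}

\emph{Step 4: the fixed point.} Let $\delta=\lambda^{-k/4}$. The indicator of $E=E_i'$ lies between the $\delta^{-1}$-Lipschitz functions
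\[
\varphi^-=\min\{1,\dist(\cdot,E^c)/\delta\},\qquad\varphi^+=(1-\dist(\cdot,E)/\delta)_+.
\]
By \eqref{eq:bdry}, $\int(\varphi^+-\varphi^-)\le C\Lambda\sqrt\delta$. Define $g^\pm$ in the same way for $F_j'$.

The integral in $G_{ij}(a)$ lies between the two integrals $\int\varphi^\pm(M^{-k}x)g^\pm(M^k\psi_ax)\dd x$. By \eqref{eq:W} and \eqref{eq:equi}, these are within $C\lambda^{-k/2}/\delta$ of $\int_{\T^6}\varphi^\pm(z)g^\pm(W)$. By the density bound in Step 3, the latter are within $C\Lambda\sqrt\delta$ of the left-hand side of \eqref{eq:limit}. Hence
\[
|G(a)-\bar\chi a|\le C\Lambda^{2C_1}|a|^2+C\Lambda\lambda^{-k/8}.
\]
Take $\varrho=c\Lambda^{-2C_1}$ with $c$ small, and then $k\ge C\log\Lambda$ with $C$ large. The right-hand side is at most $\bar\chi\varrho$ for $|a|\le\varrho$. So $a\mapsto a-G(a)/\bar\chi$ maps this ball of $\mathcal V$ into itself, and Brouwer's theorem gives a zero of $G$.
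\end{proof}

\subsection{Iteration over the scales}
Let $\G_j$ be the grid partition of $\T^2$ into squares of side $r_j=2^{-L^j}$. We write $\mathcal A\perp\mathcal B$ when two partitions are independent.

\begin{lemma}\label{lem:iterate}
For a sufficiently large absolute integer $L$ there are maps $S_j$, $j\ge0$, with $S_j\G_j\perp\G_j$. The map $S_0$ is one step of scale $r_0$, and $S_{j+1}$ is obtained by adding steps of scale $r_j$ before and after $S_j$. The number $n_j$ of steps in $S_j$ is at most $CL^j$.
\end{lemma}

\begin{proof}
Let $S_0$ be the translation by $(\frac14,\frac14)$. Then $S_0\G_0\perp\G_0$. The induction rests on the following claim, in which $C$ does not depend on $L$.

\emph{If $S$ consists of $n$ steps, $i\in\{j,j+1\}$ and $S\G_i\perp\G_j$, then there is a composition $\phi$ of at most $C(n+L^{j+1})$ steps of scale $r_j$ such that $\phi S\G_i\perp\G_{j+1}$.}

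Identify each open cell of $\G_j$ with $Q$ by
\[
x\mapsto\bigl(\dist(x_1/r_j,2\Z),\dist(x_2/r_j,2\Z)\bigr).
\]
This is well defined on $\T^2$ because $1/r_j$ is even. The copies of $v_*$ in adjacent cells are mirror images and are tangent to the common edge. They therefore agree on that edge, and together they form a step of scale $r_j$.

By hypothesis, $S\G_i$ cuts each cell into $r_i^{-2}$ sets of equal area. If $B(x,\delta)$ meets two sets of $S\G_i$, then $S^{-1}x$ is within $e^{C_0n}\delta$ of the lines of $\G_i$. Such points have area at most $4e^{C_0n}\delta/r_i$. After rescaling to $Q$, the partitions induced on a cell by $S\G_i$ and by $\G_{j+1}$ thus have complexity at most $\Lambda=4e^{C_0n}r_{j+1}^{-2}$.

Apply Lemma~\ref{lem:exact} in every cell, with the same $k\le C(n+L^{j+1})$. The correcting fields have compact support in their cells, so after a cutoff in time they form one more step of scale $r_j$. The resulting map $\phi$ consists of $2k+1$ steps. If $E\in\G_i$, and $F\in\G_{j+1}$ lies in the cell $Q'\in\G_j$, then
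\[
|\phi SE\cap F|=\frac{|SE\cap Q'|}{|Q'|}|F|=|E||F|.
\]
This proves the claim.

Apply it to $S_j$ with $i=j$, obtaining $\phi$. Then $(\phi S_j)^{-1}\G_{j+1}\perp\G_j$, so we can apply it to $(\phi S_j)^{-1}$ with $i=j+1$, obtaining $\phi'$. The map $S_{j+1}=\phi S_j(\phi')^{-1}$ satisfies $S_{j+1}\G_{j+1}\perp\G_{j+1}$. Moreover $n_{j+1}\le C_2(n_j+L^{j+1})$, with $C_2\ge1$ independent of $L$. If $L\ge2C_2$, induction gives $n_j\le2C_2L^j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mixer}]
Arrange all the steps of Lemma~\ref{lem:iterate} in order, so that $S_j$ occupies an interval $[t_j^-,t_j^+]$ and these intervals increase with $j$. The total duration is at most $C\sum_jL^{j+1}\tau(r_j)\le C$ by \eqref{eq:budget}. We thus obtain a block $u$.

Let $X$ solve $\mathrm dX=u(\theta(t),X)\dd t+\sqrt{2\nu}\dd B$ with $X_0$ uniformly distributed. Then $X_t$ is uniform for every $t$, and
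\[
\langle\mathcal Se_\xi,e_\zeta\rangle=\E\bigl[e_\xi(X_0)\overline{e_\zeta(X_T)}\bigr].
\]
By \eqref{eq:reg}, the clock changes the drift by at most $C\nu^{1/3}$.

Fix $j$ and let $Y=X_{t_j^-}$. Outside $[t_j^-,t_j^+]$ we have $\int\|u\|_{L^\infty}\dd t\le C\sum_{i\ge j}L^ir_i\le C\sqrt{r_j}$. Inside this interval, $\int\|\nabla u\|_{L^\infty}\dd t\le C_0n_j\le C_3\log(1/r_j)$. Gronwall's inequality gives
\[
\E|X_0-Y|+\E|X_T-S_jY|\le C\bigl(\sqrt{r_j}+r_j^{-C_3}\nu^{1/3}\bigr).
\]
The cells of $\G_j$ containing $Y$ and $S_jY$ are independent. Replacing $e_\xi$ and $e_\zeta$ by their cell averages, which have mean zero, we get $|\E[e_\xi(Y)\overline{e_\zeta(S_jY)}]|\le C(|\xi|+|\zeta|)r_j$. Consequently,
\[
|\langle\mathcal Se_\xi,e_\zeta\rangle|\le C(|\xi|+|\zeta|)\bigl(\sqrt{r_j}+r_j^{-C_3}\nu^{1/3}\bigr).
\]
Take the largest $j$ with $r_j^{C_3}\ge\nu^{1/6}$. If there is none, then $\nu\ge c$ and the lemma is trivial. Otherwise $r_j^L=r_{j+1}<\nu^{1/(6C_3)}$, and both terms are bounded by a positive power of $\nu$.
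\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:transport}}\label{sec:main}

From now on, constants may depend on the dimension.

\subsection{Combining the blocks}

\begin{lemma}\label{lem:random}
For $d\ge2$ there are $T,\beta>0$, independent of $\omega$, and a random divergence-free field $u$ on $\R\times\T^d$ with the following properties. It satisfies \eqref{eq:reg} and vanishes for $t\notin[1,T-1]$. For every $\nu\in(0,1]$ and every $\nu$-clock $\theta$, the solution operator of $u(\theta(t),x)$ satisfies $\E\|\Phi^\nu_{0,T}\|_0^2\le C\nu^\beta$.
\end{lemma}

\begin{proof}
First let $d=2$. Run a reversed cascade block, then the mixing block, then an independent cascade block. Reversing a field, $u(t)\mapsto-u(T-t)$, replaces its solution operator by the adjoint. Moreover $T-\theta(T-t)$ is again a clock. The full operator is therefore $D\mathcal S\widetilde D^*$, where $D$ and $\widetilde D$ are independent and both satisfy Lemma~\ref{lem:cascade}.

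Bound $\|\cdot\|_0$ by the Hilbert--Schmidt norm on mean-free functions. Applying \eqref{eq:avg} first to $D$ and then to $\widetilde D$ gives
\[
\E\|D\mathcal S\widetilde D^*\|_0^2\le C\sum_{\zeta\ne0}|\zeta|^{-3/2}\,\E\|\widetilde D\mathcal S^*e_\zeta\|_{L^2}^2
\le C\sum_{\xi,\zeta\ne0}\frac{|\langle\mathcal Se_\xi,e_\zeta\rangle|^2}{|\xi|^{3/2}|\zeta|^{3/2}}.
\]
By Lemma~\ref{lem:mixer}, the terms with $|\xi|,|\zeta|\le R$ contribute at most $CR^3\nu^{2\beta_0}$. The matrix $|\langle\mathcal Se_\xi,e_\zeta\rangle|^2$ has row and column sums at most $1$. By the Cauchy--Schwarz inequality, the other terms contribute at most
\[
C\Bigl(\sum_{|\xi|>R}|\xi|^{-3}\Bigr)^{1/2}\Bigl(\sum_{\zeta\ne0}|\zeta|^{-3}\Bigr)^{1/2}\le CR^{-1/2}.
\]
The choice $R=\nu^{-\beta_0/2}$ proves the lemma with $\beta=\beta_0/4$.

For $d>2$, run the planar field successively in the variables $(x_1,x_i)$, $i=2,\dots,d$. The $i$th operator is the tensor product of a planar operator $\Psi_i$ and the heat semigroup in the other variables. Replacing $\Psi_i$ by the average over $(x_1,x_i)$ changes it by at most $\|\Psi_i\|_0$ in norm. After all these replacements, the product is the average over $\T^d$. Hence $\|\Phi^\nu_{0,T}\|_0\le\sum_i\|\Psi_i\|_0$.
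\end{proof}

\subsection{Selection of a realization}
We need two stability estimates in the operator norm on $L^2$. If $\widetilde\Phi$ is the solution operator of another divergence-free field $\widetilde u$, then
\begin{equation}\label{eq:stab}
\|\Phi^\nu_{0,T}-\Phi^{\nu'}_{0,T}\|\le\tfrac12|\log(\nu/\nu')|,\qquad
\|\Phi^\nu_{0,T}-\widetilde\Phi^\nu_{0,T}\|\le\sqrt{T/\nu}\,\|u-\widetilde u\|_{L^\infty}.
\end{equation}
In each case the difference $g$ of two solutions solves \eqref{eq:ADE} with zero datum and a source $\operatorname{div}h$, so $\|g(T)\|_{L^2}^2\le\frac1{2\nu}\int_0^T\|h\|_{L^2}^2\dd t$. The second estimate follows with $h=(\widetilde u-u)\widetilde f^\nu$. For the first, $h=(\nu-\nu')\nabla f^{\nu'}$, and the energy identity gives the bound $|\nu-\nu'|/(2\sqrt{\nu\nu'})$. Now subdivide the interval between $\nu$ and $\nu'$.

The next lemma is a form of the selection argument in \cite[Section 4.4]{LLT}.

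\begin{lemma}\label{lem:select}
Let $F\ge0$ be a random function on $(0,1]$ with $|F(\nu)-F(\nu')|\le|\log(\nu/\nu')|$ and $\E F(\nu)^2\le C\nu^\beta$. Then some realization satisfies $F(\nu)^3\le16C\beta^{-1}\nu^{\beta/2}$ for all $\nu\in(0,1]$.
\end{lemma}

\begin{proof}
By Fubini's theorem, some realization has $\int_0^1F(s)^2s^{-\beta/2}\dd s/s\le2C/\beta$. We have $F\ge F(\nu)/2$ on $[\nu e^{-F(\nu)/2},\nu]$, so this integral is at least $F(\nu)^3\nu^{-\beta/2}/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\theta(t)=t$. Lemmas~\ref{lem:random} and~\ref{lem:select}, together with \eqref{eq:stab}, give a deterministic field with $\|\Phi^\nu_{0,T}\|_0\le C\nu^{\beta/6}$ for all $\nu\in(0,1]$. Repeat it $m$ times, where $m\beta/6\ge q+d/2$. Add a unit of time with zero velocity at each end.

The operator $e^{\nu\Delta}$ maps $L^1$ to $L^2$, and $L^2$ to $L^\infty$, with norm at most $C\nu^{-d/4}$. On mean-free data, the full operator thus maps $L^1$ to $L^\infty$ with norm at most $C\nu^q$. Finally, rescale the time interval of length $mT+2$ to $[0,1]$. This multiplies the velocity and the diffusivity by a constant depending only on $d$ and $q$. The regularity follows from \eqref{eq:reg}.
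\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
We use time reversal, as in \cite{DEIJ}. Subtracting a constant, assume that $f_0$ and $f_1$ are mean free. The solutions $f^\nu$ are uniformly bounded and weakly equicontinuous in time. A subsequence converges, weakly-$*$ at every time, to a bounded transport solution $f$ with $f(0)=f_0$ and $f(1)=0$.

The field $-u(1-t)$ has solution operator $(\Phi^\nu_{0,1})^*$, whose norm $\|\cdot\|_0$ also tends to zero. So it has a bounded transport solution $g$ with $g(0)=f_1$ and $g(1)=0$. The function $f(t)+g(1-t)$ is the required solution.
\end{proof}

\section{Proof of Theorem~\ref{thm:time}}\label{sec:time}

\begin{proof}[Proof of (1)]
We may assume $\nu_d\le1/2$ and, as before, $\omega(r)\le\sqrt r$. By \eqref{eq:I}, the sets
\[
\mathcal N_i=\{\nu\in(0,\nu_d]:2^{i-1}\le I_\omega(\nu)<2^i\},\qquad i\ge0,
\]
cover $(0,\nu_d]$. For each nonempty $\mathcal N_i$ we construct an admissible field of duration $T_i=C2^i$ with $\|\Phi^\nu_{0,T_i}\|_0\le\nu$ for $\nu\in\mathcal N_i$. Running these fields in order proves (1), since $\sum_{j\le i}T_j\le CI_\omega(\nu)$ for $\nu\in\mathcal N_i$.

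Let $\ell=(\inf\mathcal N_i)^8$, which may be zero, and define the modulus
\[
\widetilde\omega(r)=\frac{\omega(r)+\omega(\sqrt{\ell r})}{1+\omega(\sqrt\ell)}.
\]
For $r\ge\ell$ we have $\omega/2\le\widetilde\omega\le2\omega$. For $r<\ell$, concavity gives $\widetilde\omega(r)\ge\frac12\omega(\ell)\sqrt{r/\ell}$. By \eqref{eq:I}, therefore, $I_{\widetilde\omega}(0)\le2I_\omega(\ell)+4\le C2^i$.

Apply Theorem~\ref{thm:main} to $\widetilde\omega$ with $q=4$, and slow the field down to the interval $[0,T_i]$. If the constant in $T_i$ is large, the resulting field $\widetilde u$ has $\|\widetilde u(t)\|_{C^{\widetilde\omega}}\le c$, with $c$ as small as we wish. For $\nu\in\mathcal N_i$ and $\nu_d$ small, $\nu T_i\le C\nu\log(1/\nu)\le\sqrt\nu$. Hence $\|\widetilde\Phi^\nu_{0,T_i}\|_0\le C(\nu T_i)^4\le C\nu^2$.

If $\ell=0$, then $\widetilde\omega=\omega$ and we are done. Otherwise, let $u$ be the spatial mollification of $\widetilde u$ at scale $\ell$. Its increments over distances $r\ge\ell$ are at most $2c\,\omega(r)$, and $|\nabla u|\le Cc\,\omega(\ell)/\ell$. So $u$ is admissible. Also $\|u-\widetilde u\|_{L^\infty}\le\omega(\ell)\le\nu^4$. By \eqref{eq:stab}, $\|\Phi^\nu_{0,T_i}\|_0\le C\nu^2+\nu^3\le\nu$.
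\end{proof}

\begin{proof}[Proof of (2)]
Let $X$ and $X'$ be diffusions in $\R^d$ with drift $u$ and diffusivity $\nu$. Start them from the same uniformly distributed point of $[0,1)^d$, and let them be independent given that point. Put $\rho(s)=\E|X_s-X_s'|$. For $s\le t\le I_\omega(\nu)/40$ and $\nu_d$ small, Jensen's inequality and \eqref{eq:I} give
\[
\rho(s)\le2\sqrt{d\nu t}+\int_0^s\omega(\rho)\le\frac{\nu^{1/4}}{10}+\int_0^s\omega(\rho).
\]
On the other hand,
\[
\int_{\nu^{1/4}/10}^{1/10}\frac{\mathrm dr}{\omega(r)}\ge\frac1{10}I_\omega(\nu^{1/4})\ge\frac1{40}I_\omega(\nu)\ge t.
\]
Comparison with $\dot r=\omega(r)$ yields $\rho(t)\le1/10$. For the mean-free function $g=e^{2\pi ix_1}$, we conclude that
\[
\|(\Phi^\nu_{0,t})^*g\|_{L^2}^2=\E\cos\bigl(2\pi(X_t-X'_t)_1\bigr)\ge1-2\pi\rho(t)\ge\tfrac14.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:auto}}\label{sec:auto}

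In this section constants may depend on $\omega$. We turn time into the last coordinate, and we add a smooth region in which the return time varies.

\subsection{The autonomous field}
Let $d\ge3$ and write points as $(x,z)\in\T^{d-1}\times\T$. Choose a nonzero $\chi\in C_c^\infty(\frac12,\frac34)$ with $0\le\chi\le1/(4\pi)$, and set
\[
U^1=\bigl(-\chi'(z)\sin2\pi x_1,\,0,\dots,0,\,1+2\pi\chi(z)\cos2\pi x_1\bigr).
\]
This field is smooth and divergence free, and its last component is at least $1/2$. Let $\varphi_t$ be its flow. Let $R(x)$ be the time needed to go from $(x,0)$ to height $1$. The function $R$ is smooth. It is not constant, since $R<1$ when $x_1=0$ and $R>1$ when $x_1=\frac12$.

Let $u$ and $T$ be given by Lemma~\ref{lem:random} on $\T^{d-1}$. Put $b=1/10$, $\Gamma=T/b$, and
\[
U(x,z)=U^1(x,z)+\bigl(\Gamma u(\Gamma z,x),0\bigr),\qquad0\le z<1.
\]
This field is divergence free, and it belongs to $C^\omega$ by \eqref{eq:reg}. The difference $U-U^1$ is compactly supported in $\{0<z<b\}$.

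Let $P_t$, $P^1_t$ and $P^0_t$ be the semigroups generated by $\mathcal L_\nu=\nu\Delta+U\cdot\nabla$, by $\nu\Delta+U^1\cdot\nabla$ and by $\nu\Delta+\partial_z$. Thus $P_t=(\Phi^\nu_{0,t})^*$. Each has the form $g\mapsto\E_yg(X_t)$ for a diffusion that preserves Lebesgue measure. If an event $\mathcal E$ has probability at most $\eps$ from every starting point $y$ in a set $\Omega$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:rare}
\|\E_y[\one_{\mathcal E}g(X_t)]\|_{L^2(\Omega)}\le\sqrt\eps\,\|g\|_{L^2}.
\end{equation}
Let $\Pi$ denote the average in $x$, and let $\Sigma=\{-b<z<0\}$.

\begin{lemma}\label{lem:slab}
For some realization of $u$, the operator norm $F(\nu)=\|\one_\Sigma(P_{3b}-\Pi P^0_{3b})\|$ tends to zero as $\nu\to0$.
\end{lemma}

\begin{proof}
For $-b<z<0$ let $z_t=z+t+\sqrt{2\nu}B_t$, and let $\varsigma$ be the first time at which $z_t=0$. Put $\theta(s)=\Gamma z_{\varsigma+s/\Gamma}$ for $0\le s\le T$. By the strong Markov property, the law of $\theta$ does not depend on $z$. If $\theta$ is a $(\nu/\Gamma)$-clock, let $\eps(\theta)=\|\Phi^{\nu/\Gamma}_{0,T}\|_0$ for the field $u(\theta(s),x)$. Otherwise let $\eps(\theta)=0$.

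By Doob's inequality, the event
\[
\sup_{t\le3b}\sqrt{2\nu}|B_t|\le\frac{\delta_{\nu/\Gamma}}{2\Gamma}
\]
fails with probability at most $C\nu^{1/3}$. On this event, $z_t$ is the last coordinate of the diffusion up to time $3b$. Moreover $\varsigma\le2b$, the function $\theta$ is a clock, and the drift in $x$ vanishes outside $[\varsigma,\varsigma+b]$. Given $B$, the transition operator of the $x$ coordinate then differs from $\Pi$ by at most $\eps(\theta)$ in norm.

The Cauchy--Schwarz inequality and \eqref{eq:rare} now give $F(\nu)\le(\E_B\eps(\theta)^2)^{1/2}+C\nu^{1/6}$. Averaging over $u$ with Lemma~\ref{lem:random}, we get $\E F(\nu)^2\le C\nu^{\min\{\beta,1/3\}}$. By \eqref{eq:stab}, Lemma~\ref{lem:select} applies.
\end{proof}

\subsection{The spectral gap}
We use the following theorem of Wei \cite[Theorem 1.3]{Wei}. If $\mathcal L$ generates a contraction semigroup on a complex Hilbert space, and $\|(\mathcal L-i\mu)f\|\ge c\|f\|$ for all real $\mu$ and all $f$ in its domain, then $\|e^{t\mathcal L}\|\le e^{\pi/2-ct}$.

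\begin{proof}[Proof of Theorem~\ref{thm:auto} for $d\ge3$]
Fix the realization given by Lemma~\ref{lem:slab}. Since $e^{\pi/2}<5$, it suffices to verify Wei's hypothesis for $\mathcal L_\nu$ on mean-free functions, uniformly in $\nu\in(0,1]$.

Suppose it fails. Then there is a sequence of triples $(\nu,\mu,f)$, with $f$ mean free and $\|f\|_{L^2}=1$, along which $(\mathcal L_\nu-i\mu)f=o(1)$. Errors in functions are measured in $L^2$. Pairing with $f$ gives $\nu\|\nabla f\|_{L^2}^2\to0$, and so $\nu\to0$ by Poincar\'e's inequality. Uniformly for $0\le t\le2$,
\begin{equation}\label{eq:quasi}
P_tf=e^{i\mu t}f+o(1),\qquad P^1_tf=f\circ\varphi_t+o(1),\qquad P^0_tf=f(x,z+t)+o(1).
\end{equation}
The first relation is Duhamel's formula. The second follows from the energy estimate $\|P^1_tf-f\circ\varphi_t\|_{L^2}^2\le\nu\int_0^t\|\nabla(f\circ\varphi_s)\|_{L^2}^2\dd s$, and the third is proved in the same way. With Lemma~\ref{lem:slab}, these give
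\begin{equation}\label{eq:loop}
f(x,z)=e^{-3ib\mu}\,\Pi f(z+3b)+o(1)\qquad\text{on }\Sigma.
\end{equation}

On $\Omega=\{b\le z<1\}$, let $h\le2$ be the time the flow $\varphi$ needs to reach height $1$. From a point with $h>t$, the trajectory stays in $\Omega$ up to time $t$, at a positive distance from the support of $U-U^1$. With probability $1-o(1)$, uniformly in the starting point, the diffusions for $U$ and $U^1$ avoid this support up to time $t$. They have the same law until they reach it. By \eqref{eq:rare} and \eqref{eq:quasi},
\begin{equation}\label{eq:prop}
f=e^{-i\mu t}f\circ\varphi_t+o(1)\qquad\text{on }\{h>t\},
\end{equation}
uniformly in $t$.

By \eqref{eq:loop}, $f=\Pi f+o(1)$ on $\Sigma=\{h<b\}$. Let $g(z)=e^{-i\mu z}\Pi f(z)$ for $-b<z<0$. Then \eqref{eq:prop} shows that $\|g(\cdot+t)-g\|_{L^2(-b,-t)}=o(1)$, uniformly for $0<t<b$. Squaring and integrating in $t$, we see that the variance of $g$ tends to zero. Thus $f=ae^{-i\mu h}+o(1)$ on $\Sigma$ for a bounded sequence of constants $a$. Using \eqref{eq:prop} with $t=b,2b,\dots$ extends this to
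\[
f=ae^{-i\mu h}+o(1)\qquad\text{on }\Omega.
\]
For $2b<z<3b$ we have $h=R(x)-z$. Substitution into \eqref{eq:loop} yields
\[
a\Bigl(1-\int_{\T^{d-1}}e^{-i\mu R(x)}\dd x\Bigr)\longrightarrow0.
\]

The modulus of this integral is continuous in $\mu$ and less than $1$ for $\mu\ne0$. By the Riemann--Lebesgue lemma, its upper limit as $|\mu|\to\infty$ is at most $|\{\nabla R=0\}|<1$. Along a subsequence, therefore, $a\to0$ or $\mu\to0$.

In either case, $\widetilde f=f-a$ is $o(1)$ on $\Omega$ and satisfies $\widetilde f=e^{-2ib\mu}P_{2b}\widetilde f+o(1)$. A diffusion started in $\{0\le z<b\}$ lies in $\Omega$ at time $2b$ with probability $1-o(1)$. By \eqref{eq:rare}, $\widetilde f=o(1)$ on all of $\T^d$. This is impossible, since $f$ is mean free and has norm $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:auto} for $d=2$]
The case $U=0$ is clear. Otherwise write $U=\nabla^\perp H$, where $H=\alpha\cdot x+H_0$ and $H_0\in C^1(\T^2)$. By Dirichlet's theorem, there are $s\to\infty$ and $n_s\in\Z^2$ with $n_s-s\alpha\to0$. Let $g_s=\exp(2\pi i(sH_0+n_s\cdot x))$. Then
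\[
U\cdot\nabla g_s=2\pi i\,U\cdot(n_s-s\alpha)\,g_s\longrightarrow0
\]
uniformly. On $[0,1)^2$ we have $g_s=e^{2\pi isH}+o(1)$, so the Riemann--Lebesgue lemma gives $\limsup|\int g_s|\le|\{U=0\}|<1$. The mean-free part of $g_s$ thus has $L^2$ norm bounded below.

An energy estimate shows that $\limsup_{\nu\to0}\|\Phi^\nu_{0,t}g_s-g_s\|_{L^2}\le t\|U\cdot\nabla g_s\|_{L^2}$. Letting $s\to\infty$, we find $\lim_{\nu\to0}\|\Phi^\nu_{0,t}\|_0=1$ for every $t$.
\end{proof}

\end{document}
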